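\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\be}{\mathbf e}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sn}{\mathsf n}
\newcommand{\lo}{\preccurlyeq}
\newcommand{\go}{\succcurlyeq}
\renewcommand{\Re}{\operatorname{Re}}
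\renewcommand{\Im}{\operatorname{Im}}

\title{The optimal growth exponent of Sobolev norms\\
for the cubic nonlinear Schr\"odinger equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $H^s$ norm of a smooth solution of the defocusing cubic Schr\"odinger equation on the two dimensional torus is known to grow at most like $t^{s-1+\varepsilon}$. We prove that the exponent $s-1$ in this a priori estimate is optimal for every $s>1$. For each large $T$ we construct a smooth solution, initially small in any prescribed Sobolev norm, whose $H^s$ norm reaches $T^{s-1-\varepsilon}$ before time $T$.

The solutions start near small finite gap solutions depending on one variable. Harmonics of the finite gap solution drive three wave interactions among the high modes, and its actions and angles can be chosen so that these interactions follow a feedback law. A Birkhoff normal form of high order and an arithmetic decomposition of the remaining modes control the errors.
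\end{abstract}

\tableofcontents

\section{Introduction and main result}

\subsection{The growth problem}

We consider the equation
\begin{equation}\label{NLS}
\im\partial_t u=-\Delta u+|u|^2u,\qquad (x,y)\in\T^2=(\mathbb R/2\pi\Z)^2 .
\end{equation}
Smooth solutions are global \cite{B93}, and the conservation laws bound their $H^1$ norm. A higher Sobolev norm can therefore become large only if energy moves to high frequencies. Bourgain \cite{B00} asked whether this happens, and how fast. For an integer $m\ge2$ and $1<s\le m$, the fastest possible growth is described by
\[
\cG_{s,m}(T):=\sup\big\{\|u(t)\|_{H^s}\ :\ \|u(0)\|_{H^m}\le1,\ 0\le t\le T\big\}.
\]
Polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}, and were improved by Zhong \cite{Zh}. The theorem of Planchon, Tzvetkov and Visciglia \cite{PTV} for surfaces, with the $L^4$ estimate of \cite{B93}, gives $\cG_{m,m}(T)\le C_\varepsilon T^{m-1+\varepsilon}$ for $T\ge1$ and all $\varepsilon>0$. By interpolation with $H^1$,
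\begin{equation}\label{upper}
\cG_{s,m}(T)\le C_\varepsilon T^{s-1+\varepsilon}.
\end{equation}
Our result is the matching lower bound.

\begin{theorem}\label{main}
Let $m\ge2$ be an integer, $1<s\le m$ and $\varepsilon>0$. There are $c,T_0>0$ such that for every $T\ge T_0$ equation \eqref{NLS} has a smooth solution with
\[
\|u(0)\|_{H^m}\le T^{-c},\qquad \sup_{0\le t\le T}\|u(t)\|_{H^s}\ge T^{s-1-\varepsilon}.
\]
In particular
\[
\lim_{T\to\infty}\frac{\log\cG_{s,m}(T)}{\log T}=s-1 .
\]
\end{theorem}

Together with \eqref{upper}, this determines the time needed for norm inflation.

\begin{corollary}\label{cortime}
Fix $m,s$ as above and $\delta\in(0,1]$. The infimum of the times in which a solution of \eqref{NLS} can go from $\|u\|_{H^m}\le\delta$ to $\|u\|_{H^s}\ge\mathcal K$ is $\mathcal K^{1/(s-1)+o(1)}$ as $\mathcal K\to\infty$.
\end{corollary}

The lower bound holds also on $\T^d$ for $d>2$, since solutions need not depend on all the variables.

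Earlier work on the problem falls into three groups. The first concerns finite growth from small data. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved that the time in Corollary \ref{cortime} is finite. Guardia and Kaloshin \cite{GK} obtained amplification by a factor $\mathcal K$ in time $\mathcal K^C$ for some constant $C$, from data that are small in $L^2$. For data small in $H^s$ their bound on the time is superpolynomial.

The second group concerns the one dimensional solutions contained in \eqref{NLS}. Faou, Gauckler and Lubich \cite{FGL} proved long time stability of plane waves. Maspero and Procesi \cite{MP} did so for many small finite gap solutions, by combining the Birkhoff coordinates of the one dimensional equation with a normal form on $\T^2$. Instability of these objects in $H^s$, $0<s<1$, is due to Hani \cite{Ha} and to Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP}.

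The third group concerns unbounded orbits. They were found on $\mathbb R\times\T^2$ by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}, and recently on $\T^2$ by Chen \cite{Chen}. For each $s>2$ Chen constructs a solution with $\log\|u(t)\|_{H^s}\asymp(\log t/\log\log t)^{1/2}$, which grows more slowly than any power of $t$. That paper is the closest to this one. In particular, it introduces the use of a harmonic of a one dimensional solution, tuned through the actions, as the fourth vertex of a resonant rectangle.

\begin{remark}
In Theorem \ref{main} the datum depends on $T$, as in \cite{CKSTT,GK}. Bourgain \cite{B00} conjectured the bound $O(t^\varepsilon)$ for every solution. The theorem shows that no bound with an exponent below $s-1$ holds uniformly on a neighborhood of zero, in any Sobolev topology. It does not provide a single solution that attains the rate $t^{s-1}$.
\end{remark}

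\subsection{Scheme of the proof}

A wave of frequency $N$ and energy of order one has amplitude $N^{-1}$. Four such waves interact in time $N^2$. Three of them interact in time $N$ if the fourth wave is a low frequency background of size one. This is the origin of the exponent $s-1$. The difficulty is to pass through about $\log T$ scales, losing almost no energy and keeping the background in phase throughout.

\smallskip\noindent\emph{Step one: the frequencies.} The energy is carried by four modes at the vertices of a square. Adjacent vertices merge, and produce a square larger by the factor $\sqrt2$. Between two mergers each mode is split and recombined, which lets us displace it horizontally by a small generic amount. Every interaction then needs its own harmonic of the background.

\smallskip\noindent\emph{Step two: the normal form.} As in \cite{MP}, we subtract the square of the mass from the Hamiltonian and use Birkhoff coordinates on the axis. We then normalize to high order. For generic displacements the normal form has a finite dimensional invariant subspace, on which only the intended interactions occur. Genericity arguments of this kind come from \cite{CKSTT,PP}.

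\smallskip\noindent\emph{Step three: steering.} The coefficient of an interaction is a sum of many monomials in the Birkhoff coordinates. By integrability these monomials rotate independently, so their sum can approximate any slowly varying function of time. Each interaction thus becomes the three wave system of nonlinear optics \cite{ABDP}, with a coefficient that we control. We give a feedback law that empties the used modes to very high accuracy. Brouwer's theorem provides a datum for which the autonomous equation obeys this law.

\smallskip\noindent\emph{Step four: the other modes.} We cannot exclude accidental instabilities outside the invariant subspace. However, the linearized equation splits into invariant sectors, and each sector is unstable at a bounded number of scales only. Errors therefore grow at most polynomially.

\medskip\noindent\emph{Structure of the paper.} Section \ref{sec:nf} defines the frequencies and states the normal form, which is constructed in Section \ref{sec:cons}. Sections \ref{sec:dyn} and \ref{sec:out} contain steps three and four. Theorem \ref{main} is proved in Section \ref{sec:proof}, and the existence of generic frequencies in Appendix \ref{app}.

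\section{A Birkhoff normal form result}\label{sec:nf}

\paragraph{Parameters.} We fix $m$ and a large integer $\kappa$, then a large $K_1$, then a large integer $K$. Finally $R$ is a prime that tends to infinity. We write $X\lo Y$ for $X\le R^{o(1)}Y$. Put
\begin{gather*}
L=\lceil\log R\rceil,\qquad J=2\lceil\kappa\log_2R\rceil,\qquad N_j=2^{j/2}R,\qquad r_j=R^{-m}N_j^{-1},\\
g=R^{-m-1/2},\qquad \rho=g^{1/3},\qquad \varpi=r_JN_J^{-m},\qquad \eta=L^{-100},\qquad\eta'=L^3\eta .
\end{gather*}
At level $j$ the energy sits in modes of frequency about $N_j$ and amplitude $r_j$. The background modes have amplitude about $\rho$, and their cubic harmonics have size $g$. A mode is regarded as empty when it has size $\varpi$. We often use
\begin{equation}\label{scales}
r_j\le R^{-1/2}g,\qquad g/N_j=R^{-1/2}r_j,\qquad \rho^2\le R^{-1},\qquad \varpi\le R^{-2}r_j .
\end{equation}

\paragraph{Mass shift.} Integrals are taken with the normalized measure, and $M(u)=\int|u|^2$. Multiplying $u$ by $e^{2\im Mt}$ changes no norm and turns \eqref{NLS} into $\im\dot u_\xi=\partial H/\partial\bar u_\xi$, where
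\[
H=H_2+\tfrac12\int|u|^4-M(u)^2,\qquad H_2=\sum_\xi|\xi|^2|u_\xi|^2 .
\]
We identify $\Z^2$ with $\Z[\im]$. For an integer $P$ prime to $5$, chosen below, we work on the invariant subspace of functions with spectrum in the lattice
\[
\Gamma=\{(x,y)\in\Z^2:\ x\equiv2y \bmod 5,\ \ y\equiv0\bmod RP\}.
\]
A frequency is \emph{axial} if $y=0$ and \emph{transverse} otherwise.

\paragraph{High modes.} A \emph{high mode} is a frequency $\zeta=RP\gamma_\zeta+h_\zeta$, with \emph{shape} $\gamma_\zeta\in\Z[\im]$ and \emph{offset} $h_\zeta\in\Z$. Set $p_\zeta=h_\zeta\Re\gamma_\zeta$. A \emph{reaction} $e=(\zeta_1,\zeta_2;\zeta_3)$, with \emph{legs} $\zeta_1,\zeta_2$ and \emph{hypotenuse} $\zeta_3$, is a triple of high modes such that
\begin{equation}\label{react}
\gamma_1\perp\gamma_2,\qquad\gamma_1+\gamma_2=\gamma_3,\qquad p_1+p_2=p_3 .
\end{equation}
Then
\[
\zeta_1+\zeta_2-\zeta_3=k_e:=h_1+h_2-h_3,\qquad |\zeta_1|^2+|\zeta_2|^2-|\zeta_3|^2=\lambda_e:=h_1^2+h_2^2-h_3^2 .
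\]
We put $c_e=(k_e^2-\lambda_e)/2=(h_1-h_3)(h_2-h_3)$.

\begin{definition}\label{defblock}
A \emph{merger} is a single reaction. Its legs are its inputs and its hypotenuse is its output.

A \emph{swap} has inputs $X,Y$ of shapes $(1+\im)\gamma$ and $\im(1+\im)\gamma$, and outputs $X',Y'$ of the same shapes. It has four \emph{inner modes} $\sn_1,\dots,\sn_4$, of shapes $\gamma,\im\gamma,\im\gamma,-\gamma$. Its reactions are the two \emph{splittings} $(\sn_1,\sn_2;X)$, $(\sn_3,\sn_4;Y)$ and the two \emph{fusions} $(\sn_1,\sn_3;X')$, $(\sn_2,\sn_4;Y')$.

Swaps and mergers are called \emph{blocks}.
\end{definition}

Fix $\alpha\in\Z[\im]$. For $0\le j\le J$ and $k\in\Z/4\Z$ let $\sA^j_k$ be a high mode of shape $2\im^k(1+\im)^j\alpha$. Level $j<J$ consists of twelve blocks, in the following order.
\begin{itemize}
\item The swaps $D_0^+,D_0^-,D_2^+,D_2^-$. The swap $D_k^\pm$ has inputs $\sA^j_k,\sA^j_{k+1}$ and outputs $\sB_k^\pm,\sB_{k+1}^\pm$.
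\item The swaps $X_0,X_2,X_1,X_3$. The swap $X_k$ has inputs $\sB_k^-,\sB_{k+1}^+$ and outputs $\sC_k^-,\sC_{k+1}^+$.
\item The four mergers $(\sC_k^+,\sC_{k+1}^-;\sA^{j+1}_k)$.
\end{itemize}
The modes $\sA,\sB,\sC$ are called \emph{outer}. The swaps $D_k^+$ will take only about half of the content of their inputs, and we call them \emph{partial}. All other blocks are \emph{complete}.

\paragraph{Base modes.} To each reaction $e$ we attach $3(2L^2+1)$ \emph{triples} of axial frequencies
\begin{equation}\label{triple}
(k_1,k_2,k_3)=(k_e-\pi',\ k_e-\pi,\ k_e-\pi-\pi'),\qquad \pi=\mathfrak u\,(h_1-h_3),\quad\pi'=(h_2-h_3)/\mathfrak u,
\end{equation}
where the positive integer $\mathfrak u$ depends on the triple. They satisfy $k_1+k_2-k_3=k_e$ and $k_1^2+k_2^2-k_3^2=\lambda_e$. These frequencies are the \emph{base modes}; the offset of a base mode $k$ is $h_k=k$.

Let $\Lambda$ be the set of all high and base modes, so that $|\Lambda|=O(L^3)$. Let $\cR\subset\Z^\Lambda$ be the group generated by the vectors
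\[
\be_{\zeta_1}+\be_{\zeta_2}-\be_{\zeta_3}-\be_{k_1}-\be_{k_2}+\be_{k_3},
\]
one for each triple. Every $\ell\in\cR$ satisfies $\sum\ell_\zeta=0$, $\sum\ell_\zeta\zeta=0$ and $\sum\ell_\zeta|\zeta|^2=0$.

\paragraph{Genericity.} The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{generic}
For large $R$ one can choose $\alpha$, $P$, the offsets and the triples so that \eqref{react} holds for all reactions and:
\begin{itemize}
\item[\rm(G0)] $|\alpha|,P,|h_\zeta|\lo1$ and $\alpha\equiv2+\im\bmod5$. The offsets of the modes of $\Lambda$ are distinct multiples of $5$.
\item[\rm(G1)] If $\ell\in\Z^\Lambda$, $|\ell|_1\le K+1$, $\sum\ell_\zeta=1$ and $(\sum\ell_\zeta h_\zeta)^2=\sum\ell_\zeta h_\zeta^2$, then $\ell\in\be_\zeta+\cR$ for some $\zeta\in\Lambda$.
\item[\rm(G2)] If the high mode $\zeta$ is not the hypotenuse of $e$, then $2(h_\zeta^2+\lambda_e)-(h_\zeta+k_e)^2$ is not a square modulo $P$.
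\end{itemize}
\end{lemma}

By (G0), $\Lambda\subset\Gamma$. For a high mode $\zeta$ of level $j$, the numbers $|\zeta_x|$, $|\zeta_y|$ and $|\zeta|$ are all $N_jR^{o(1)}$, and $5\nmid\zeta_y$.

\paragraph{The normal form.} We denote the new variables by $w=(w_\xi)_{\xi\in\Gamma}$. For axial frequencies we write $z_k=w_{(k,0)}$ and $I_k=|z_k|^2$. A monomial is \emph{resonant} if it commutes with the mass, the momentum and $H_2$. It is \emph{separated} if its axial factors have $|k|\le R^{1/10}$ and its transverse factors have $|\xi_x|\ge R^{1/2}$.

\begin{theorem}\label{nf}
There is a symplectic map $\cT$, defined on a ball of $\ell^1(\Gamma)$ whose radius is independent of $R$, such that $H\circ\cT=H_2+Z+Z_{\rm rem}$. Here $Z$ is a sum of resonant monomials of degree between $4$ and $K$, with uniformly bounded coefficients, and the vector field of $Z_{\rm rem}$ is $O(\|w\|_{\ell^1}^K)$ in $\ell^1$. On this ball $\|\cT^{\pm1}w\|_{H^\sigma}\le C\|w\|_{H^\sigma}$ for $\sigma=2,s,m$, and $\cT$ sends finitely supported sequences to smooth functions. Moreover:
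\begin{itemize}
\item[(i)] The part of $Z$ without transverse factors is a function $Z_0(I)=-\frac12\sum I_k^2+O(I^3)$.
\item[(ii)] A separated monomial of $Z$ with two transverse factors is $|w_\xi|^2$ times an axial monomial of degree at least $4$. Its coefficient is $O(|\xi_x|^{-1})$.
\item[(iii)] Let $\mu=z_{k_1}z_{k_2}\bar z_{k_3}$ for a triple of the reaction $e$. If $\bar\mu\,w_\xi w_{\xi'}\bar w_\zeta$ is resonant and separated, with three transverse factors, then its coefficient is $-2/c_e+O(R^{-1/2})$. (If $\xi=\xi'$ it is half of this.)
\end{itemize}
\end{theorem}

From now on we factor out the flow of $H_2$. This leaves $Z$ and the bound on $Z_{\rm rem}$ unchanged.

\begin{corollary}\label{onLambda}
No monomial of $Z$ has exactly one factor outside $\Lambda$. If all the factors of a monomial are in $\Lambda$, its vector of exponents lies in $\cR$. Furthermore
\begin{equation}\label{ZL}
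Z|_\Lambda=Z_0(I)+\sum_{\zeta\ \rm high}\sigma_\zeta(z)|w_\zeta|^2+\sum_e2\Re\big(\bar G_e\,w_{\zeta_1}w_{\zeta_2}\bar w_{\zeta_3}\big)+Z',\qquad G_e=\sum_\mu b_\mu\mu .
\end{equation}
The last sum is over the triples of $e$, and $b_\mu=-2/c_e+O(R^{-1/2})$. Each monomial of $Z'$ has either at least four high factors, or three high and at least five base factors. The coefficients of $\sigma_\zeta$ are $O(|\zeta_x|^{-1})$. One has $\sigma_\zeta=\sigma_\zeta^0(I)+\sigma_\zeta^1(z)$, where $\sigma_\zeta^0=O(I^2)$ and $\sigma^1_\zeta=O(z^6)$.
\end{corollary}

\begin{proof}
A monomial with one factor $\xi\notin\Lambda$ gives $\ell\in\Z^\Lambda$ with
\[
\textstyle\sum\ell_\zeta=1,\qquad \xi=\sum\ell_\zeta\zeta,\qquad|\xi|^2=\sum\ell_\zeta|\zeta|^2 .
\]
Hence $(\sum\ell_\zeta h_\zeta)^2\equiv\sum\ell_\zeta h_\zeta^2$ modulo $R$. Both sides are $\lo1$, so they are equal. By (G1), $\xi\in\Lambda$, a contradiction.

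If $\ell$ is the vector of exponents of a monomial on $\Lambda$, the same argument gives $\ell+\be_\zeta\in\be_{\zeta'}+\cR$. By conservation of momentum $\zeta'=\zeta$, so $\ell\in\cR$.

Since the triples are disjoint, the base part of $\ell$ is a combination of triples, and it determines $\ell$. By conservation of mass, a nonzero combination involves at least two triples if the number of high factors is even. If that number is odd, the combination involves an odd number of triples, counted with multiplicity. The rest follows from Theorem \ref{nf}.
\end{proof}

Thus each monomial on $\Lambda$ contains each reaction with a well defined integer \emph{multiplicity}. We count splittings in the direction from the hypotenuse to the legs, and fusions and mergers in the opposite direction.

\section{Construction of the normal form}\label{sec:cons}

We use the following result of Maspero \cite[Theorems 1.1 and 1.2]{Ma}, rescaled to our normalization. See \cite{GrK} for the global theory.

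\begin{theorem}\label{birk}
There is a symplectic map $\Psi(z)=z+O(z^3)$, defined near $0$ in $\ell^2(\Z)$, in whose variables the mass and the momentum of the one dimensional equation are $\sum I_k$ and $\sum kI_k$, and its energy depends only on $I$. The maps $\Psi^{\pm1}$ are analytic on a ball of the $\ell^1$ space with weight $e^{a|k|}$, of radius independent of $a\ge0$. For $\sigma\ge1$ they satisfy $\|\Psi^{\pm1}z\|_{H^\sigma}\le2\|z\|_{H^\sigma}$ if $\|z\|_{\ell^2}$ is small enough.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{nf}]
The map $\Psi$ commutes with phase rotations and translations. In particular it preserves sequences supported in $5\Z$. Write $u=q+\psi$, with $q=\Psi(z)$ axial and $\psi$ transverse. Then
\begin{equation}\label{Hexp}
\begin{split}
H=H_2+\widetilde Z_0(I)&+2\int\big(|q|^2-M(q)\big)|\psi|^2+\Re\int\bar q^{\,2}\psi^2\\
&+2\Re\int\bar q\,|\psi|^2\psi+\tfrac12\int|\psi|^4-M(\psi)^2,
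\end{split}
\end{equation}
where $H_2$ is now written in the variables $(z,\psi)$.

Let $V_2$, $V_4$ and $V_0$ be the axial vector fields of $H_2$, of the quartic part of $H$, and of $\widetilde Z_0$. They are related by
\begin{equation}\label{conj}
D\Psi\,(V_2+V_0)=V_2\circ\Psi+V_4\circ\Psi .
\end{equation}
Average this identity along the periodic flow of $V_2$, denoting averages by brackets. We get $V_0=(D[\Psi])^{-1}[V_4\circ\Psi]$. So $V_0$ is analytic on $\ell^1$, and $\widetilde Z_0=-\frac12\sum I_k^2+O(I^3)$. The cubic terms of \eqref{conj} show that, for a triple of $e$, the coefficient of $z_{k_1}z_{k_2}\bar z_{k_3}$ in $q_{k_e}$ is $2/(\lambda_e-k_e^2)=-1/c_e$.

Hence $H-H_2$ has an analytic vector field on $\ell^1$. In each degree it is a sum of monomials that conserve mass and momentum and have bounded coefficients. Such polynomials are closed under Poisson brackets. The nonzero divisors of $H_2$ are integers, so the class is also preserved by the homological equation. By Young's inequality the corresponding flows are analytic on weighted $\ell^1$ spaces and tame in $H^\sigma$.

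We apply the usual Lie transforms, up to degree $K$, in two phases. First we remove the nonresonant monomials with two transverse factors. Then we remove those with three or more. The axial part is not affected, which gives (i) and the general statements of the theorem.

Consider the first phase. A bracket that contributes to a separated monomial with two or three transverse factors is of one of two kinds. Either it contracts a transverse index, whose first coordinate is within $KR^{1/10}$ of that of an external factor, up to sign. Or it is a bracket with $\widetilde Z_0$, which creates no new indices.

The terms of \eqref{Hexp} that are quadratic in $\psi$ and enter these brackets have divisors $\gtrsim|\xi_x|$. For $\bar q^{\,2}\psi^2$ this is clear. For the other term, $|q|^2-M(q)$ has mean zero, so the two transverse factors have different first coordinates. By induction, all the relevant coefficients of the generators, and of the terms they produce, are $O(|\xi_x|^{-1})$. This proves (ii). It also shows that the separated terms cubic in $\psi$ change by $O(R^{-1/2})$.

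The second phase does not change the terms quadratic in $\psi$. The cubic ones change by brackets of a nonresonant generator with resonant terms, and such brackets are nonresonant. This proves (iii).
\end{proof}

\section{Dynamics on $\Lambda$}\label{sec:dyn}

\subsection{Data and controls}

Level $j$ will occupy a time interval $[t_j,t_{j+1}]$, with $t_0=0$. It is made of $n=C_0L$ \emph{slots} of length
\[
d_j=(gr_j)^{-1},
\]
where $C_0$ depends only on $m$ and $\kappa$. Each slot is assigned in advance to at most one reaction of level $j$, which is then \emph{active}; the schedule is given in Section \ref{sec:steer}. Each slot also carries a \emph{control} $v\in\C$ with $|v|\le v_*$, an absolute constant.

Fix $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$. For a reaction $e$ of level $j$ let
\[
V_e(t)=\sum v\,\varphi\big((t-t')/d_j\big),
\]
the sum being over the slots $[t',t'+d_j]$ assigned to $e$. We set $t_{-1}=0$ and $t_{J+1}=t_J$. The interval $[t_{j-1},t_{j+2}]$ is shorter than $4nd_j$. Expand $V_e$ on it in a Fourier series $\sum\hat V_\nu e^{-\im\nu t}$ of period $4nd_j$, and keep the $2L^2+1$ lowest harmonics. The error is $O(L^{-B})$ for every $B$. To each harmonic $\nu$ we assign three triples of $e$.

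We choose reference actions $\bar I_k=\rho^2R^{o(1)}$ for the base modes, with three properties:
\begin{itemize}
\item $\bar I_{k_3}=\bar I_{k_1}+\bar I_{k_2}$ for each triple;
\item $M_\mu:=|b_\mu|(\bar I_{k_1}\bar I_{k_2}\bar I_{k_3})^{1/2}$ lies between $100v_*g$ and $101v_*g$;
\item $|\ell\cdot\bar I|\go\rho^2$ whenever $\sum\ell_k=1$, $|\ell|_1\le3$ and $\ell$ is not the vector $\be_{k_1}+\be_{k_2}-\be_{k_3}$ of a triple.
\end{itemize}
A random choice of $\bar I_{k_1},\bar I_{k_2}$ in the allowed range does this, because there are only $O(L^9)$ vectors $\ell$.

Three vectors of almost equal lengths can be rotated to have any small sum. So there are continuous real functions $\theta_\mu(\hat V)$, for $|\hat V|\le v_*$, such that $\sum M_\mu e^{\im\theta_\mu(\hat V)}=g\hat V$ for the three triples of a harmonic.

The initial datum $w(0)$ is supported in $\Lambda$. It equals $r_0$ on the four modes $\sA^0_k$, equals $\varpi$ on all inner modes, and vanishes on the other high modes. For each triple,
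\begin{equation}\label{data}
z_{k_1}=\bar I_{k_1}^{1/2},\qquad z_{k_2}=\bar I_{k_2}^{1/2},\qquad z_{k_3}=I_\mu^{1/2}e^{-\im\phi_\mu},\qquad|I_\mu-\bar I_{k_3}|\le\rho^3 .
\end{equation}
The numbers $I_\mu$ and $\phi_\mu$ are parameters. In all cases $u(0)=\cT w(0)$ is smooth and
\begin{equation}\label{small}
\|u(0)\|_{H^m}\le R^{-1/2}.
\end{equation}

For a reaction $e$ of level $j$ define
\[
\Omega_\mu(I)=(\partial_{I_{k_1}}+\partial_{I_{k_2}}-\partial_{I_{k_3}})Z_0-(\sigma^0_{\zeta_1}+\sigma^0_{\zeta_2}-\sigma^0_{\zeta_3})=I_{k_3}-I_{k_1}-I_{k_2}+O(R^{o(1)}\rho^4),
\]
and let $\delta_e$ be the value of $\sigma^0_{\zeta_1}+\sigma^0_{\zeta_2}-\sigma^0_{\zeta_3}$ at time $t_{j-1}$. We say that $e$ is \emph{tuned} if, for each of its triples, with harmonic $\nu$,
\begin{equation}\label{tuned}
\Omega_\mu(I(t))=\nu,\qquad\arg\big(b_\mu\,\mu(t)\,e^{\im(\delta_e+\nu)t}\big)=\theta_\mu(\hat V_\nu)\qquad\text{at }t=t_{j-1}.
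\end{equation}

\subsection{A priori bounds and error terms}

A mode is \emph{spent} if it is an inner mode of a finished swap, or an input of a finished complete block. Let $w^\perp$ be the part of $w$ outside $\Lambda$. We will propagate the following bounds, stated for $t\in[t_j,t_{j+1}]$.
\begin{itemize}
\item[(A1)] $\|w^\perp\|_{\ell^2}\le R^{-K_1}$.
\item[(A2)] $|I_k-\bar I_k|\le2\rho^3$ for all base modes.
\item[(A3)] All high modes have modulus at most $2r_j$. Spent modes, and inner modes of swaps not yet begun, have modulus at most $2\varpi$. Outputs of blocks of level $i>j$ have modulus at most $R^{-1/4}r_i$.
\item[(A4)] $|e^{\im\delta_et}G_e-gV_e(t)|\le\eta g$ for all reactions of levels $j-1$, $j$, $j+1$.
\end{itemize}
For the other reactions we only use that $|G_e|\le CL^2g$.

By \eqref{upper} and \eqref{small}, $\|w\|_{H^2}\le R^{C}$ up to time $t_J$, with $C$ independent of $K_1$ and $K$. Interpolating with (A1) gives
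\begin{equation}\label{l1}
\|w^\perp\|_{\ell^1}\le R^{C-K_1/4}.
\end{equation}
So the solution stays in the domain of $\cT$. Also, the forces exerted on $\Lambda$ by $w^\perp$ and by $Z_{\rm rem}$ are smaller than any prescribed power of $R^{-1}$, once $K_1$ and $K$ are large. They are dominated by all the errors below, and we omit them in this section.

\begin{lemma}\label{base}
As long as {\rm(A1)--(A3)} hold, the base actions vary by $\lo r_j^2$ after time $t_j$. In particular {\rm(A2)} holds with strict inequality. If the reactions of levels $j-1,j,j+1$ are tuned, then {\rm(A4)} holds with $\eta/2$ in place of $\eta$.
\end{lemma}

\begin{proof}
By \eqref{ZL} and \eqref{scales}, during level $j$
\[
|\dot I_k|\lo gr_j^3+g^2r_j^2/N_j+r_j^4+\rho^5r_j^3\lo gr_j^3,\qquad\Big|\frac{d}{dt}\arg z_k+\partial_{I_k}Z_0\Big|\lo r_j^2 .
\]
The first bound, integrated over the levels $\ge j$, gives the first claim.

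Let $e$ be a tuned reaction of level $j$. On $[t_{j-1},t_{j+2}]$ the phase in \eqref{tuned} has derivative $\lo r_j^2$. It therefore changes by $\lo r_j^2d_j\le R^{-1/2}$. Also $|b_\mu\mu|=M_\mu(1+O(R^{o(1)}\rho))$. Summing over the triples, $e^{\im\delta_et}G_e$ equals $g$ times the truncated Fourier series of $V_e$, up to $O(R^{-1/3}g)$.
\end{proof}

To empty a mode down to size $\varpi$ we need errors that shrink with the modes concerned. They come from the following lemma.

\begin{lemma}\label{parity}
Every monomial of $Z|_\Lambda$ has even total degree in the inner modes of each swap. Fix a block. Let $\cP$ consist of the inner modes of all swaps, and the inputs of all complete blocks, up to and including that block. Then no monomial has total degree one in $\cP$.
\end{lemma}

\begin{proof}
Let the splittings of a swap have multiplicities $\mathfrak m_1,\mathfrak m_2$ and its fusions $\mathfrak m_3,\mathfrak m_4$. The exponents of its inner modes are, up to a common sign, the four differences $\mathfrak m_a-\mathfrak m_b$ with $a\le2<b$. Their sum is even, and they vanish only if the four multiplicities are equal.

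Suppose that a monomial has degree one in $\cP$. Then it contains no inner mode of $\cP$, so each swap concerned has a single multiplicity $\mathfrak m$. We go through the complete blocks in order. Whenever the exponents of the two inputs have the same parity, both must vanish.

Assume that the mergers of the previous level have multiplicity zero; for level $0$ this condition is empty. Then $\sA_0$ and $\sA_1$ have the same exponent, so $\mathfrak m(D_0^-)=-\mathfrak m(D_0^+)$. The exponents of the inputs of $X_0$ then differ by $2\mathfrak m(D_0^+)$. So both vanish, and $\mathfrak m(D_0^\pm)=\mathfrak m(X_0)=0$. The same holds for $D_2^\pm$ and $X_2$. Each remaining block of the level has inputs with equal exponents, hence has multiplicity zero. By induction every exponent in $\cP$ vanishes, a contradiction.
\end{proof}

In a slot of level $j$ we measure time in units of $d_j$ and amplitudes in units of $r_j$. We write $\hat\varpi=\varpi/r_j$. For the three modes of the active reaction set
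\[
U_a=r_j^{-1}\exp\big(\im t\,\sigma^0_{\zeta_a}(I(t_{j-1}))\big)\,w_{\zeta_a}.
\]
The \emph{ideal system} is
\begin{equation}\label{ideal}
\im U_1'=v\varphi\,U_3\bar U_2,\qquad\im U_2'=v\varphi\,U_3\bar U_1,\qquad\im U_3'=\bar v\varphi\,U_1U_2 .
\end{equation}

\begin{lemma}\label{errors}
Assume {\rm(A1)--(A4)} in a slot of level $j$. In the above units, the active modes solve \eqref{ideal} up to errors $f_\zeta$. Every other high mode undergoes a phase rotation, up to an error $f_\zeta$. One always has $|f_\zeta|\le C\eta$, and in addition:
\begin{itemize}
\item[(i)] If $\zeta$ is an inner mode, $|f_\zeta|$ is at most $C\eta$ times the sum of the moduli of the inner modes of the same swap.
\item[(ii)] If $\zeta$ is spent, $|f_\zeta|\le C\eta\hat\varpi$.
\item[(iii)] If $\zeta$ is an input of the current block and this block is complete, then $|f_\zeta|\le C\eta(\hat\varpi+a+b^2)$. Here $a$ is the largest modulus of its inputs, and $b$ that of its inner modes, if any.
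\item[(iv)] If $\zeta$ is an output of a block of level $i>j$, then $|f_\zeta|\lo R^{-1/2}r_i/r_j$.
\end{itemize}
\end{lemma}

\begin{proof}
We go through the terms of \eqref{ZL}. The terms $\sigma_\zeta|w_\zeta|^2$ only rotate $w_\zeta$. For an active mode, the speed of rotation left in $U_a$ is $\lo(g^2/N_j+r_j^2)d_j\lo R^{-1/2}$.

The cubic terms of levels $j-1,j,j+1$ differ from the ideal ones by a coefficient $O(\eta)$, by (A4). In the cubic terms of lower levels all three modes are spent. In those of higher levels the hypotenuse is $\le R^{-1/4}r_i$, and each leg is either as small or an inner mode. The normalized coefficients of these two groups are $O(L^2)$. Since each term is a product of the other two modes of a reaction, the stated bounds follow for the cubic terms.

A monomial of $Z'$ contributes $\lo R^{-1/2}$ times the product of any two of its other normalized high factors, by \eqref{scales}. Lemma \ref{parity} now gives (i)--(iii). For (iv), conservation of momentum provides another high factor of frequency $\gtrsim|\zeta|$, and its modulus is $O(r_i)$.
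\end{proof}

There are $O(L^2)$ slots in all. Consequently the moduli of the inner modes of a swap are $\varpi(1+O(\eta'))$ when it begins. The modulus of a spent mode changes by at most $O(\eta'\varpi)$ in the rest of the evolution. The outputs of a block of the current level are $O(\eta')$, in normalized units, when we first feed them. The last condition of (A3) is improved by (iv).

\subsection{The feedback law}\label{sec:steer}

If $\im\bar vU_1U_2\bar U_3$ is real, the phases in \eqref{ideal} stay constant. The moduli $a_1,a_2,a_3$ then solve
\[
a_1'=\mp|v|\varphi\,a_2a_3,\qquad a_2'=\mp|v|\varphi\,a_1a_3,\qquad a_3'=\pm|v|\varphi\,a_1a_2 .
\]
We call $(a_1^2+a_2^2)/2$ the \emph{mean} and $a_1^2-a_2^2$ the \emph{mismatch} of the legs. The mismatch is conserved. One slot of the ideal system can perform the following operations.
\begin{itemize}
\item[(O1)] Multiply the mean by a given factor in $[1/20,20]$. This requires that $a_3\ge1/10$ before and after, and that the mismatch be at most one percent of the mean before and after.
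\item[(O2)] Reduce a mean in $[1/3,2/3]$ to $1/5$, starting from $U_3=0$ and a small mismatch. Here we take $v>0$, and we use the same $v$ when $U_3$ is merely small.
\item[(O3)] Bring $U_3$ to zero, if $a_3\le100\,a_1a_2$. This takes $|v|\le a_3/(a_1a_2)$.
\end{itemize}
In each case $v$ is a continuous function of the state at the beginning of the slot, and is bounded by an absolute constant. This defines $v_*$.

Choose scales $\varsigma_0>\dots>\varsigma_{i_*}=\hat\varpi$, with $\varsigma_0^2=1/5$ and successive ratios in $[1/2,2/3]$. The blocks are executed one after another, as follows.

\paragraph{Growth stage of a swap.} Apply (O1) alternately to the two splittings, taking both means through the values $\varsigma_{i_*-1}^2,\dots,\varsigma_1^2$. If the swap is complete, finish each splitting with (O3), which empties the input. If it is partial, finish by bringing both means to $\frac12+\Delta$. Here $\Delta\in[-\frac1{10},\frac1{10}]$ is a parameter of that swap.

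\paragraph{Decay stage of a swap.} In round $i=0,\dots,i_*$, bring the means of the two fusions to $\varsigma_i^2$. Use (O2) for $i=0$ and (O1) afterwards. Each round ends with a correction.
\begin{itemize}
\item If the swap is complete and $\varsigma_i^2\ge\hat\varpi$, apply (O3) to the two splittings.
\item If the swap is partial, apply (O1) to the first splitting so as to make $|w_{\sn_1}|=|w_{\sn_3}|$.
\end{itemize}

\paragraph{Mergers.} In round $i$, bring the mean of the two inputs to $\varsigma_i^2$, again by (O2) and (O1).

\medskip
This takes $O(L)$ slots per level, which fixes $C_0$. Unused slots have $v=0$.

Let us check that the steps can be carried out. We use Lemma \ref{errors} and Gronwall's inequality over one slot.

When the inner modes have size $\varsigma$, each target mean is reached with an error $O(\eta\varsigma^2)$. In round $0$ of a decay stage or of a merger the error is $O(\eta')$. Targets are absolute, so these errors do not add up. The mismatch of each splitting stays $O(\eta'\varsigma^2)$ during growth.

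In a partial swap, the mismatch of the fusions is $O(\eta)$ after growth. The corrections keep it $O(\eta'\varsigma_i^2)$. The two fusions have the same mismatch, as we see below.

In a complete swap, the corrections and Lemma \ref{errors}(iii) keep the inputs of size $O(\eta'(\varsigma_i^2+\hat\varpi))$. These corrections use $|v|=O(\eta')$, and change the inner modes by a relative amount $O(\eta'^2)$ only. The inputs end with modulus $O(\eta'\hat\varpi)$.

It remains to bound the mismatch in complete blocks. For a complete swap with inputs $X,Y$, and for a merger with inputs $X,Y$, define respectively
\[
\cD=|w_X|^2-|w_Y|^2+|w_{\sn_1}|^2-|w_{\sn_3}|^2,\qquad\cD=|w_X|^2-|w_Y|^2 .
\]
The reactions of the block conserve $\cD$. Let $\cD_i$ be its normalized value at the beginning of round $i$, and $\cD_{i_*+1}$ its final value. If $|\cD_i|\le2\eta^{1/2}\varsigma_i^2$ in all rounds up to the $i$th, then round $i$ can be carried out. In that case Lemma \ref{errors} gives
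\begin{equation}\label{drift}
|\cD_{i+1}-\cD_i|\le C\eta\,\varsigma_i^2 .
\end{equation}

For $X_0$ and $X_2$ the quantity $\cD$ cannot be predicted accurately enough in advance, because terms of $Z'$ exchange mass between the outputs of $D_k^+$ and $D_k^-$. The parameter $\Delta$ of $D_k^+$ is there to compensate for this. Let $\chi$ be a continuous cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. For $X_0$ and $X_2$ put
\begin{equation}\label{F}
\cF=\cD_0+\sum_{i=0}^{i_*}\chi_i\,(\cD_{i+1}-\cD_i),\qquad\chi_i=\prod_{l\le i}\chi\big(\cD_l/(\eta^{1/2}\varsigma_l^2)\big).
\end{equation}
Only the rounds with $\chi_i\ne0$ enter this formula.

\begin{proposition}\label{steer}
Assume {\rm(A1)}, {\rm(A2)} and {\rm(A4)}. Suppose that the controls follow the rules above, and that $\cF=0$ for each swap $X_0,X_2$ already finished. Then {\rm(A3)} holds with strict inequalities, and $|w_{\sA^j_k}(t_j)|=r_j(1+o(1))$. The next block can be carried out, except possibly for the decay stage of $X_0$ or $X_2$. For such a swap,
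\[
\cF=-2\Delta+O(\eta'),
\]
and if $\cF=0$ then its decay stage can be completed.
\end{proposition}

\begin{proof}
Suppose that $i$ is the first index with $|\cD_i|>\eta^{1/2}\varsigma_i^2$. By \eqref{drift}, $\cF=\cD_i+O(\eta\varsigma_i^2)\ne0$. So if $\cF=0$ there is no such index, all rounds can be carried out, and $\cD_{i_*+1}=0$.

We return to unnormalized units and keep account of the mass. Each monomial changes the high actions by a multiple of its vector of exponents. Summing the contributions according to multiplicity defines the \emph{extent} $E_e(t)$ of each reaction, with $E_e(0)=0$. The action of a high mode is its initial value, plus the extents of the reactions that feed it, minus those of the reactions that consume it. For an outer mode $\zeta$, let $q(\zeta)$ be the extent of the reaction that feeds it; put $q(\sA_k^0)=r_0^2$.

In a swap let $E_1,E_2$ be the extents of the splittings and $E_3,E_4$ those of the fusions. The inner actions are $\varpi^2+E_a-E_b$, with $a\le2<b$. So both fusions have mismatch $E_1-E_2$.

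Write $\approx$ for equality up to $O(\eta'\varpi^2)$. Spent modes hardly change. Hence the following relations hold at all times after the block concerned is finished.
\begin{itemize}
\item In any swap $E_3\approx E_4\approx(E_1+E_2)/2$, because the final means are $\approx\varpi^2$.
\item In a partial swap $E_1\approx E_2$.
\item In a complete swap with inputs $X,Y$ one has $E_1\approx q(X)$ and $E_2\approx q(Y)$. For $D_k^-$ one must first subtract the corresponding extents of $D_k^+$ from the right hand sides.
\item In a merger $E_e\approx(q(X)+q(Y))/2-\varpi^2$.
\item For $k=0,2$, the swap $X_k$ gives $q(\sB_k^-)\approx q(\sB_{k+1}^+)$. Indeed this difference is $\cD$, which vanishes at the end of $X_k$ and depends only on spent modes afterwards.
\end{itemize}
Let $\delta_j$ be the largest difference between the four numbers $q(\sA^j_k)$. For $k=0,2$, the four outputs of $D_k^\pm$ have
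\[
q\approx\tfrac14\big(q(\sA^j_k)+q(\sA^j_{k+1})\big)
\]
once $X_k$ is finished. The later blocks only take averages and subtract $\varpi^2$. Therefore
\[
\delta_{j+1}\le\tfrac12\delta_j+C\eta'\varpi^2 .
\]
Since $\delta_0=0$, we get $\delta_j=O(\eta'\varpi^2)$ for all $j$. Similarly $q(\sA^j_k)=r_j^2+O(\varpi^2)$.

For every complete block other than $X_0$ and $X_2$, the quantity $\cD$ is $\approx q(X)-q(Y)$, which is $O(\eta'\varpi^2)$. So all its rounds can be carried out. For $X_0$ and $X_2$ the two inputs have normalized contents $\frac12\mp\Delta+O(\eta')$. This gives $\cD_0=-2\Delta+O(\eta')$, and by \eqref{drift} the same holds for $\cF$.

Finally, each mode has modulus at most $(1+o(1))\varpi$ when it becomes spent. With the remarks after Lemma \ref{errors}, this improves (A3).
\end{proof}

\section{The modes outside $\Lambda$}\label{sec:out}

\begin{proposition}\label{out}
If $K_1$ is large and $K$ is large in terms of $K_1$, then {\rm(A1)--(A4)} on $[0,t]$, with $t\le t_J$, imply $\|w^\perp(t)\|_{\ell^2}\le\frac12R^{-K_1}$.
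\end{proposition}

\begin{proof}
By Corollary \ref{onLambda},
\[
\im\dot w^\perp=\mathcal H(t)w^\perp+\mathcal S(t)\bar w^\perp+f,\qquad\|f\|_{\ell^2}\lo\rho^K+\|w^\perp\|_{\ell^1}\|w^\perp\|_{\ell^2}.
\]
The operators $\mathcal H$ and $\mathcal S$ come from the monomials with exactly two factors outside $\Lambda$, and $\mathcal H$ is selfadjoint. We show that the linear flow has norm at most $R^{C}$ on $\ell^2$, with $C$ independent of $K_1$ and $K$. Since $w^\perp(0)=0$, the proposition then follows from Duhamel's formula and \eqref{l1}.

\smallskip\noindent\emph{Invariant sectors.} Let $\xi\in\Gamma\setminus\Lambda$. If $\xi_x\equiv h_\zeta\bmod R$ for some $\zeta\in\Lambda$, then $\zeta$ is unique and $\xi=\zeta+D$ with $D\in R\Z^2\setminus\{0\}$. We put $\xi$ in the sector labelled by $\pm D$. The remaining modes form one further sector.

Suppose that a monomial links $\xi=\zeta+D$ to $\xi'\notin\Lambda$. Replace $\xi$ by $\zeta$, reduce modulo $R$ as in Corollary \ref{onLambda}, and apply (G1). This gives $\xi'=\zeta'\pm D$ for some $\zeta'\in\Lambda$. So the sectors are invariant, and we may estimate the flow on each one separately.

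\smallskip\noindent\emph{Classification of the terms.} Only $\mathcal S$ changes the $\ell^2$ norm. It comes from the products of $\bar w_\xi\bar w_{\xi'}$ with a monomial on $\Lambda$. There are $\lo1$ such monomials, and each defines an operator bounded by a constant times its modulus.

The monomial must contain a high factor. Otherwise $\xi$ and $\xi'$ are either both axial, which Theorem \ref{nf}(i) excludes, or both transverse, which is not resonant because $|\xi|\ge R$.

The terms with at least two high factors, or with one high and at least five base factors, have total norm $\lo R^{-1/2}gr_j$ during level $j$. Their integral over $[0,t_J]$ is $o(1)$.

What remains are the terms $\bar w_\xi\bar w_{\xi'}w_\zeta\,\mu$, with $\zeta$ high and $\mu$ a base monomial of degree $1$ or $3$. (A single high factor $\bar w_\zeta$ cannot be resonant.) Let $k$ and $\lambda$ be the momentum and the value of $H_2$ carried by $\mu$. With $\xi=(x,y)$ and $\xi'=(x',y')$, resonance means
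\begin{equation}\label{res}
x+x'=\zeta_x+k,\qquad y+y'=\zeta_y,\qquad(x-k)(x'-k)+yy'=\tfrac12(k^2-\lambda).
\end{equation}

We claim that $yy'\ne0$. Suppose that $y=0$. Since $|\zeta_x|\go R$ and the right hand side of the last equation is $\lo1$, either $x=k$ or $x'=k$. In the first case $\xi'=\zeta\in\Lambda$, which is excluded. In the second case $\xi'=(k,\zeta_y)$, which is not in $\Gamma$ because $5\mid k$ and $5\nmid\zeta_y$.

Thus $|yy'|\ge R|\zeta_y|/2$. As $|\xi|,|\xi'|\lo|\zeta|$, it follows from \eqref{res} that $|x|,|x'|\go R$. In particular the monomial is separated.

\smallskip\noindent\emph{Detuned terms.} Suppose that $\mu$ is not the monomial of a triple, and let $\ell$ be its vector of exponents. The number $\nu_\mu=\ell\cdot\partial_IZ_0(I(0))$ satisfies $|\nu_\mu|\go\rho^2$, by the choice of the reference actions.

To remove the term, we add to $\|w^\perp\|^2$ the usual quadratic correction, whose coefficient is proportional to $\mu w_\zeta/\nu_\mu$. The correction respects the sectors and has size $\lo r_j/\rho=o(1)$.

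By Theorem \ref{nf}(ii), the part of $\mathcal H$ without high factors acts diagonally on $\xi,\xi'$, with size $\lo\rho^4/R$. The rest of $\mathcal H$, and $\mathcal S$, are $\lo\rho r_j$. Moreover
\[
\Big|\Big(\frac d{dt}+\im\nu_\mu\Big)(\mu w_\zeta)\Big|\lo\rho\,\big(r_jr_0^2+r_j\rho^4/R+gr_j^2\big).
\]
So the correction replaces the term by one of norm
\[
\lo\frac{r_j}{\rho}\Big(\frac{\rho^4}{R}+\rho r_j+r_0^2\Big)\lo R^{-1/2}gr_j ,
\]
whose time integral is again $o(1)$.

\smallskip\noindent\emph{Tuned terms.} Let $\mu$ be the monomial of a triple of $e=(\zeta_1,\zeta_2;\zeta_3)$. Resonance implies
\[
(x-x')^2\equiv2(h_\zeta^2+\lambda_e)-(h_\zeta+k_e)^2\pmod{RP}.
\]
By (G2), $\zeta=\zeta_3$, and then the right hand side is $(h_1-h_2)^2$. Since $R$ is prime, we may order $\xi,\xi'$ so that $\xi=\zeta_1+D$ and $\xi'=\zeta_2-D$, with $D\in R\Z^2\setminus\{0\}$. The resonance condition becomes
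\begin{equation}\label{circle}
|D|^2+D\cdot(\zeta_1-\zeta_2)=0 .
\end{equation}
Now $\zeta_1-\zeta_2=2^lW+O(R^{o(1)})$, where $W$ belongs to a set of boundedly many vectors. Each pair $(l,W)$ occurs for boundedly many reactions. As $|D|\ge R$, equation \eqref{circle} forces
\[
\tfrac12|D|^2\le2^l|D\cdot W|\le2|D|^2 .
\]
Hence each sector is affected by a bounded number of reactions $e$.

By Theorem \ref{nf}(iii), the sum of these terms over the triples of $e$ has norm at most
\[
C\big(|G_e|+R^{-1/3}g\big)\,|w_{\zeta_3}| .
\]
Let $e$ have level $j$. On $[t_{j-1},t_{j+2}]$ this is at most $Cgr_j$ by (A3) and (A4), so its integral there is at most $Cn$. Before that interval $|w_{\zeta_3}|\le CR^{-1/4}r_j$, and after it $\zeta_3$ is spent. These times contribute $o(1)$.

The linear flow on each sector is therefore bounded by $e^{Cn}\le R^{C'}$, where $C'$ depends only on $m$ and $\kappa$.
\end{proof}

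\section{Proof of Theorem \ref{main}}\label{sec:proof}

It remains to find a datum for which all reactions are tuned, all controls follow the feedback law, and $\cF=0$ for every swap $X_0,X_2$.

Let $\mathcal B$ be the compact convex set of all values of the following parameters:
\begin{itemize}
\item the control $v$ of each slot, with $|v|\le v_*$;
\item the number $\Delta\in[-\frac1{10},\frac1{10}]$ of each partial swap;
\item the numbers $I_\mu$ and $\phi_\mu$ of \eqref{data}, with $|I_\mu-\bar I_{k_3}|\le\rho^3$ and $|\phi_\mu|\le C+t_J$.
\end{itemize}
Each point of $\mathcal B$ defines a smooth global solution of \eqref{NLS}. It depends continuously on the point, in $H^2$ and uniformly on $[0,t_J]$.

We define a map of $\mathcal B$ to itself by the following rules. A control $v$ is replaced by the value that Section \ref{sec:steer} prescribes from the state at the beginning of its slot. The other parameters are replaced according to
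\begin{align*}
\Delta&\ \longmapsto\ \Delta+\cF/2,\\
I_\mu&\ \longmapsto\ I_\mu-\big(\Omega_\mu(I(t))-\nu\big),\\
\phi_\mu&\ \longmapsto\ \phi_\mu-\Big(\arg\big(b_\mu\,\mu(t)\,e^{\im(\delta_e+\nu)t}\big)-\theta_\mu(\hat V_\nu)\Big).
\end{align*}
In the first line $\cF$ belongs to the swap $X_k$ that follows $D_k^+$. In the other two, $t=t_{j-1}$, where $j$ is the level of the reaction. The argument is lifted continuously from its initial value $\arg b_\mu+\phi_\mu$.

Each rule refers to the solution up to a certain time. We first define the rule on the set of parameters for which, up to that time, (A1)--(A4) hold and the hypotheses of Proposition \ref{steer} are satisfied. For the rule involving $\cF$, we impose this only through the rounds with $\chi_i\ne0$. These sets are closed. On them the rules are continuous, by Section \ref{sec:steer} and \eqref{F}.

The rules also take values in the allowed ranges. The new $\Delta$ is $O(\eta')$, by Proposition \ref{steer}. By Lemma \ref{base}, the new $I_\mu$ differs from $\bar I_{k_3}$ by $\lo\rho^4+r_0^2+gr_0$, which is much smaller than $\rho^3$. The new $\phi_\mu$ is a bounded number plus a phase accumulated at speed $o(1)$.

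By Tietze's theorem each rule extends continuously to $\mathcal B$, with values in its range. By Brouwer's theorem the resulting map has a fixed point.

Consider the solution given by this fixed point, and proceed by induction over the slots. Suppose that all the conditions hold up to the beginning of a slot. Then the rules evaluated so far are the original ones, not their extensions. Hence the reactions of the current and adjacent levels are tuned, and the control of the slot has its prescribed value. By Lemma \ref{base} and Propositions \ref{steer} and \ref{out}, the bounds (A1)--(A4) are improved, so they persist through the slot.

In the decay stage of $X_0$ or $X_2$ this argument covers all the rounds with $\chi_i\ne0$. The rule for $\Delta$ is then the original one, and it gives $\cF=0$. By Proposition \ref{steer} the stage is completed. The induction thus reaches $t_J$, and
\[
|w_{\sA^J_0}(t_J)|\ge r_J/2 .
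\]

Since $R^\kappa\le2^{J/2}\le2R^\kappa$, we have, for large $R$,
\[
t_J\le CL\,(gr_J)^{-1}\le R^{\kappa+2m+2},\qquad\|u(t_J)\|_{H^s}\ge C^{-1}r_JN_J^s\ge R^{\kappa(s-1)-m-1}.
\]
Given $\varepsilon$, choose $\kappa$ so that
\[
\frac{\kappa(s-1)-m-1}{\kappa+2m+2}>s-1-\varepsilon .
\]
Given a large $T$, choose a prime $R$ between $\frac12T^{1/(\kappa+2m+2)}$ and $T^{1/(\kappa+2m+2)}$. With \eqref{small}, this proves the two inequalities of the theorem. The value of the limit follows from \eqref{upper}. \qed

\appendix
\section{Proof of Lemma \ref{generic}}\label{app}

We first prove the required statements for indeterminate parameters, and then choose the parameters at random.

\paragraph{The linear forms $p_\zeta$.} For a swap, the relations $p_1+p_2=p_3$ have the general solution
\[
p_{X'}=p_X+f,\quad p_{Y'}=p_Y-f,\quad p_{\sn_1}=\tilde f,\quad p_{\sn_2}=p_X-\tilde f,\quad p_{\sn_3}=p_X+f-\tilde f,\quad p_{\sn_4}=p_Y-p_X-f+\tilde f,
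\]
with two new variables $f,\tilde f$. We impose $\sum_kp_{\sA_k^0}=0$. Then $\sum_kp_{\sA^j_k}=0$ for all $j$. Every $p_\zeta$ is a linear form in three of the $p_{\sA^0_k}$ and in the variables $f,\tilde f$ of all the swaps.

The swaps of level $j$ link the eight labels $(k,\pm)$ into a single cycle. Hence, as their eight variables $f$ vary, the vector $(p_{\sA_k^{j+1}})_k$ runs through the whole hyperplane of vectors with sum zero.

Write $\alpha=\alpha_1+\im\alpha_2$. Up to a sign and a power of $2$, the number $\Re\gamma_\zeta$ is one of $\alpha_1$, $\alpha_2$, $\alpha_1+\alpha_2$, $\alpha_1-\alpha_2$. We call this the \emph{direction} of $\zeta$. The outer modes of level $j$, including the $\sA^j_k$, use two of the directions, according to the parity of $j$. The inner modes of level $j$ use the other two. We need two facts.

\smallskip
(a) \emph{The forms of the outer modes of a given direction are linearly independent.} Each swap of the relevant parity has one output in that direction, and its form contains the new variable $f$. The two modes $\sA_k^{j+1}$ of that direction depend in an independent way on the variables $f$ of level $j$. Those variables do not occur in earlier outer modes of that direction.

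\smallskip
(b) \emph{Suppose that a swap has two inner modes in a given direction. Their difference, which is $f$ or $p_Y-p_X-f$ up to sign, is not proportional to the form of an outer mode of that direction.} Let the swap have level $j$. Outer modes of that direction and of lower level do not involve $f$. The form of each $\sA^{j+1}_k$ involves the variables $f$ of two of the swaps $X_0,\dots,X_3$ of level $j$, whereas our difference involves at most one. All later outer modes involve a variable of higher level.

\smallskip
In particular, two distinct modes of the same direction have nonproportional forms.

\paragraph{Identities among the high offsets.} Regard $h_\zeta=p_\zeta/\Re\gamma_\zeta$ as rational functions. Suppose that $\ell$ is supported on high modes and that
\begin{equation}\label{ident}
\Big(\sum\ell_\zeta h_\zeta\Big)^2=\sum\ell_\zeta h_\zeta^2
\end{equation}
identically. We claim that in each direction $\ell$ is either zero or a single entry $1$.

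Taking the double pole along a direction, we obtain \eqref{ident} for the modes of that direction alone. So the quadratic form $\sum\ell_\zeta h_\zeta^2$, restricted to them, has rank at most one. If it contains no inner mode, (a) shows that it contains at most one mode.

Otherwise, let $\ell_1,\ell_2$ be the coefficients, not both zero, of the two inner modes of some swap. The variable $\tilde f$ of this swap occurs in no other mode. If $\ell_1+\ell_2=0$, the form has rank at least two. So $\ell_1+\ell_2\ne0$, and we complete the square in $\tilde f$. What is left must vanish. It consists of the terms of the other modes, and a nonzero multiple of $\ell_1\ell_2$ times the square of the difference in (b).

Hence no other swap occurs, since its variable $\tilde f$ could not cancel. By (a) and (b), $\ell_1\ell_2=0$ and no outer mode occurs. In all cases at most one entry is nonzero, and \eqref{ident} shows that it is $1$.

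\paragraph{Identities with base modes.} Now regard also the numbers $\mathfrak u$ in \eqref{triple} as independent variables. Let $\sum\ell_\zeta=1$ and assume \eqref{ident} identically. Modulo $\cR$ we may assume that $\ell$ vanishes on the third mode of each triple. If $\ell$ vanishes on all base modes, the claim above gives $\ell=\be_\zeta$.

Otherwise take a triple with $(\ell_{k_1},\ell_{k_2})\ne(0,0)$, and compare the coefficients of $\mathfrak u^{\pm2}$ and $\mathfrak u^{\pm1}$ in \eqref{ident}. This gives $\ell_{k_1},\ell_{k_2}\in\{0,1\}$ and
\[
\sum\ell_\zeta h_\zeta=k_e-\ell_{k_1}\pi'-\ell_{k_2}\pi .
\]
The right hand side is one of the three modes $k$ of the triple.

Modulo $\cR$, the vector $\ell-\be_k$ is a vector $\ell'$ that vanishes on this triple and on all third modes, and satisfies
\[
\sum\ell'_\zeta=\sum\ell'_\zeta h_\zeta=\sum\ell'_\zeta h_\zeta^2=0 .
\]
The second relation shows that $\ell'$ vanishes on all base modes. The claim and the first relation then give $\ell'=0$. This proves (G1) for indeterminate parameters.

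\paragraph{The discriminants.} Let $\zeta$ be a high mode other than the hypotenuse $\zeta_3$ of $e$. Near the pole along the direction of $\zeta_3$, the offsets of the legs stay bounded. The leading part of the expression in (G2) is therefore $(h_\zeta-h_3)(h_\zeta+3h_3)$.

Either $h_\zeta$ stays bounded too, or $h_\zeta$ and $h_3$ are nonproportional forms. In both cases the expression takes negative values at real points. So it is not the square of a rational function.

\paragraph{Choice of the parameters.} At each level, replace three of the variables $f$ by three of the $p_{\sA_k^{j+1}}$. These three are taken along a spanning tree of the graph whose vertices are the four mergers, so the change of variables is integral. The forms of level $j$ become integer combinations of the coordinates attached to levels $j$ and $j+1$. Set each coordinate of level $j$ equal to
\[
5Q\,2^{\lfloor j/2\rfloor+3}\,\alpha_1\alpha_2(\alpha_1^2-\alpha_2^2)\,\mathfrak t ,
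\]
with its own integer variable $\mathfrak t$, and with $Q$ chosen below. Then every high offset is $5Q$ times an integer polynomial in $\alpha_1,\alpha_2$ and the $\mathfrak t$. Up to renaming the variables, only finitely many polynomials occur, independently of $R$.

The same is true of the expressions in (G2), after division by $(5Q)^2$. None of these polynomials is a square. For each of them there is a set of primes of positive density, modulo which a random value is a nonresidue with probability at least $1/3$. If the polynomial is a constant times a square, take the primes for which the constant is a nonresidue. Otherwise every large prime will do, by Weil's bound for character sums \cite[Chapter 11]{IK} applied in one of the variables.

Let $P$ be a squarefree product containing $\lceil(\log L)^2\rceil$ such primes for each polynomial, none of them equal to $5$. Let $Q$ be a product of $\lceil(\log L)^2\rceil$ other primes. We can take $P,Q\le e^{(\log L)^3}$.

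Put $S=e^{(\log L)^4}=R^{o(1)}$. Choose independently and uniformly:
\begin{itemize}
\item $\alpha_1,\alpha_2$ in $[S,2S]$, with $\alpha\equiv2+\im\bmod5$;
\item each $\mathfrak t$ in $[1,S]$;
\item each $\mathfrak u$ among the divisors of $Q$.
\end{itemize}
All offsets are then multiples of $5$, and are $\lo1$.

The distinctness in (G0) and the property (G1) amount to the nonvanishing of $L^{O(K)}$ nonzero Laurent polynomials of bounded degree. Each variable ranges over at least $2^{(\log L)^2}$ values. So the probability that one of them vanishes tends to zero.

Property (G2) involves $O(L^2)$ pairs $(\zeta,e)$. By the Chinese remainder theorem, each fails with probability at most $(2/3)^{(\log L)^2}+O(P/S)$. Hence all the properties hold with probability tending to one. \qed

\end{document}
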